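\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\X}{\mathsf{X}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Linearized Euler equations for hard spheres to all orders]{Derivation of the Linearized Euler Equations for Hard Spheres to All Orders in the Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

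\begin{abstract}
In this paper we study the equilibrium fluctuations of deterministic hard spheres at a fixed positive density, in any dimension $d\geq 2$. We prove that on the Euler scale the fluctuations of mass, momentum and energy follow the linearized Euler equations with the exact, non-ideal equation of state, up to an error smaller than every power of the density. In particular, the dynamics produces the whole virial series for the speed of sound, whose term of order $M$ involves clusters of $M+1$ particles. The proof uses no kinetic equation. It combines a shadowing argument with an identity along long chains of collisions, and yields an estimate which can be iterated any number of times.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The kinetic theory of a rarefied gas rests on the Boltzmann equation $\partial_t f+v\cdot\nabla_x f=Q_2(f,f)$, in which particles interact two at a time. As the density grows, larger groups of particles begin to matter. With this in mind, Ampatzoglou, Pavlovi\'c and Warner \cite{APW}, building on \cite{AP}, equipped hard spheres with additional interaction zones for groups of up to $M+1$ particles, and derived for short times the equation
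\begin{equation}\label{hob}
\partial_t f+v\cdot\nabla_x f=\sum_{j=1}^{M}\frac1{j!}Q_{j+1}(f,\dots,f).
\end{equation}
Each operator $Q_{j+1}$ acts at a single point of space, so it transports neither momentum nor energy. Whatever the value of $M$, the formal fluid limit of \eqref{hob} therefore obeys the perfect gas law. The most basic effect of density, the virial series for the pressure, is out of its reach. Our aim is to derive this effect, to every order, from the dynamics of ordinary hard spheres. We do so for sound waves and the other fluctuations around equilibrium.

The known derivations of fluid equations from hard spheres pass through the Boltzmann equation. Lanford's theorem \cite{Lan} was extended to long times by Deng, Hani and Ma \cite{DHM1,DHM2}; see \cite{DJW,OAI} for recent extensions to potentials and to fluctuations. At equilibrium, the acoustic and fluctuating hydrodynamic equations were obtained by Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGS,BGSS1,BGSS2}. In all these works the volume fraction tends to zero and the limit is a perfect gas, a point stressed in \cite{PS}. Correcting the Boltzmann equation order by order in the density does not help, since that expansion has divergent coefficients \cite{DC}.

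At fixed density, the linearized Euler equations are a long-standing conjecture, see \cite[Part I, Chapter 7]{Spo}. The conjecture amounts to showing that the currents have no overlap with conserved quantities other than mass, momentum and energy \cite{Spo,Doy}. Additional conserved quantities can be excluded in classes of regular functions \cite{GS}, but time averages belong to no such class. Euler limits with a non-ideal pressure are known after adding noise to the dynamics \cite{OVY,OX}, and one-dimensional hard rods have their own integrable hydrodynamics \cite{BDS}. To the best of our knowledge, not even the first density correction to the speed of sound had been derived for deterministic hard spheres in dimension $d\ge2$.

\subsection{Higher order corrections}
We consider spheres of unit diameter on the torus $(\R/L\mathbb Z)^d$. A particle is a point $y=(x,v)$. A configuration is a finite set $z$ of particles, and it is \emph{admissible} if no two spheres overlap. Let $\gamma$ be the standard Gaussian measure on $\R^d$ and $\varphi>0$ the activity. The Gibbs measure $\PP$ is the Poisson process of intensity
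\[
\nu(dy)=\varphi\,dx\,\gamma(dv),
\]
conditioned on admissibility. We write $p=p(\varphi)$ for the thermodynamic pressure, $\rho=\varphi p'$ for the density, and $\sigma=\varphi\rho'$. The fluctuation fields are
\begin{equation}\label{fields}
\zeta_\xi(z)=L^{-d/2}\sum_{(x,v)\in z}e^{i\xi\cdot x/L}\chi(v),\qquad \chi(v)=\Big(1,\,v,\,\frac{|v|^2-d}{\sqrt{2d}}\Big),\qquad \xi\in2\pi\mathbb Z^d\setminus\{0\}.
\end{equation}
In these variables the linearized Euler equations read $\partial_t\zeta_\xi=i\mathbf A(\xi)\zeta_\xi$, where
\begin{equation}\label{matrix}
\mathbf A(\xi)=\sum_{a=1}^d\xi_a\mathbf A_a=\begin{pmatrix}0&\xi^T&0\\ (\rho/\sigma)\,\xi&0&b\,\xi\\0&b\,\xi^T&0\end{pmatrix},\qquad b=\sqrt{\frac2d}\,\frac p\rho .
\end{equation}
The speed of sound $\mathfrak c$ is given by $\mathfrak c^2=dp/d\rho+\frac2d(p/\rho)^2$. For $d=3$ and volume fraction $\eta=\pi\rho/6$,
\begin{equation}\label{virial}
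\mathfrak c^2=\frac53+\frac{40}3\eta+54\eta^2+\cdots .
\end{equation}
The coefficient of $\eta^M$ involves the cluster integrals of up to $M+1$ spheres. Equation \eqref{hob} accounts for the first term only.

\subsection{Challenges in the derivation at positive density}
\begin{enumerate}
\item To reach an error $\varphi^k$ one has to average the currents over a number of collision times which is a large power of $1/\varphi$. Expansions over collision histories are not available on such times.
\item At this precision no event of polynomially small probability can be discarded. Recollisions, dense clusters and groups of spheres which travel together all contribute to \eqref{virial}. We need an argument that covers them without computing them.
\end{enumerate}

\subsection{Roadmap of derivation and main result in a nutshell}

\subsubsection{An almost invariant function}
The convexity of the spheres implies that extremely small random kicks do not change equilibrium correlations over polynomial times. This allows us to replace the time average of a current by a function $u$ which is almost invariant under the flow and also Lipschitz in the velocities, with a polynomially large constant. The kicks serve only to construct $u$.

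\subsubsection{Chains of collisions}
We describe $u$ by its kernels $c_s$, the mean responses of $u$ to the insertion of $s$ particles. Consider a particle which hits many others in succession. A change of its initial velocity, too small to affect $u$, makes it miss its last partner. The partners can thus be detached one at a time, from either end of the chain. Comparing the two ways of doing so shows that every kernel is nearly a collision invariant in the velocity of any isolated particle.

\subsubsection{Main result of the paper}
All errors in this argument are kernels evaluated on configurations that contain a close pair. By Hardy's inequality they are bounded by the \emph{excess} of those kernels, which measures their distance from collision invariants with constant coefficients. After a separate treatment of dense clusters, we find that the excess of $c_s$ is at most a fixed positive power of $\varphi$ times the excess of finitely many higher kernels. Iteration gives the following.

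\textbf{Informal statement of the result.} Fix $k$ and a small activity $\varphi$, and let $L\to\infty$. At time $Lt$ the field $\zeta_\xi$ equals $e^{it\mathbf A(\xi)}$ applied to its initial value, up to an error $|t||\xi|\varphi^k$ in $L^2(\PP)$.

We do not prove that the error vanishes, which is the full conjecture. The result concerns ordinary hard spheres, and we make no claim about the additional interaction zones of \cite{APW}.

Several of our tools are classical. Shadowing goes back to Anosov and Bowen \cite{Bow}, and the convexity we use is that of Sinai's theory \cite{SC}. The volume bound for dynamical clusters is as in \cite{BGSS3}, the locality argument follows \cite{Sin,Ale}, and the kernels are a Gibbsian version of the Poisson chaos kernels \cite{LP}.

\subsection*{Organization of the paper}
Section \ref{sec:dyn} collects facts about the flow, and Section \ref{sec:ker} introduces the kernels. The main result is stated in Section \ref{sec:main}, and the function $u$ is constructed in Section \ref{sec:red}. Section \ref{sec:geo} contains the geometric estimates, which are used in Section \ref{sec:good} for isolated particles and in Section \ref{sec:elim} for dense clusters. The proof is completed in Section \ref{sec:conv}.

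\section{Finite dynamics}\label{sec:dyn}

\subsection{The flow and the Gibbs measure}
We denote by $\Psi^t$ the hard sphere flow, acting on admissible configurations of any size, and by $\Phi^t$ the free flow. Null sets are ignored throughout. We use the following known facts.
\begin{itemize}
\item[(F1)] The flow is defined almost everywhere and preserves $\PP$ and each $\nu^s=\nu^{\otimes s}$ on admissible configurations \cite{Ale}.
\item[(F2)] The Georgii--Nguyen--Zessin formula \cite{NZ} holds:
\[
\E\sum_{Y\subset z,\,|Y|=s}h(Y,z\setminus Y)=\frac1{s!}\int\E\big[\ind_{\{z\cup Y\text{ admissible}\}}\,h(Y,z)\big]\,d\nu^s(Y).
\]
\item[(F3)] For $\varphi\le\varphi_0(d)$ the pressure is analytic. Moreover, changing $L\ge 8R$, or conditioning on the configuration outside the ball $B_{2R}$, changes the law of the configuration in $B_R$ by $O(R^{-\infty})$ in total variation \cite{Rue,HT}.
\item[(F4)] The number of collisions of $s$ spheres in $\R^d$ is bounded in terms of $s$ \cite{BFK}.
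\item[(F5)] In the Gibbs state with any mean velocity and temperature $\vartheta$, the mean currents of mass, momentum and energy per unit volume converge as $L\to\infty$ to the Euler fluxes with pressure $\vartheta p$. This is the virial theorem \cite[Part I, Chapter 3]{Spo}.
\end{itemize}

\subsection{Currents}
Split $z$ into the connected components of its collision graph during $[0,1]$. For a component $Z$ whose trajectories have diameter at most $L/4$, set
\[
j_a(Z)=\sum_{i\in Z}\big[x_{i,a}(1)\chi(v_i(1))-x_{i,a}(0)\chi(v_i(0))\big],\qquad a=1,\dots,d,
\]
and set $j_a(Z)=0$ otherwise. By the conservation laws, this does not depend on the origin of the coordinates. If $Z$ is the component of $y$, we define the projected current by
\[
\hat\jmath_a(y,z)=\frac{j_a(Z)}{|Z|}-\mathbf A_a\chi(v),\qquad \hat J=\sum_{y\in z}\hat\jmath(y,z),\qquad \hat J_\xi=L^{-d/2}\sum_{y\in z}e^{i\xi\cdot x/L}\,\hat\jmath(y,z).
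\]
We also write $Q=\sum_{y\in z}\chi(v)$. The next statement refers to any one scalar entry of $\hat J$.

\begin{lemma}\label{local}
There are numbers $\mathcal D(T)\le C$, independent of $L$, such that uniformly in $\varphi\le\varphi_0$ and in integers $T\le L^{1/3}$,
\[
L^{-d}\Var\Big(\frac1T\sum_{t=0}^{T-1}\hat J\circ\Psi^t\Big)=\mathcal D(T)+O(L^{-\infty}),\qquad \Cov(\hat J,Q)=O(L^{-\infty}).
\]
For fixed $T$ and $\xi\ne0$, we have $\|\frac1T\sum_{t<T}\hat J_\xi\circ\Psi^t\|^2_{L^2(\PP)}\to\mathcal D(T)$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Let $R\le L/8$. By stationarity and (F2), the expected number of particles faster than $\log R$ which start in $B_{2R}$, enter it, or emerge from a collision in it before time $\sqrt R$, is $O(R^{-\infty})$. So is the probability that, at some multiple of $1/\log R$ before time $\sqrt R$, the ball contains a path of $\log^2R$ particles with consecutive distances at most $3$.

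Off these events, only particles at distance at most $3$ can collide within a time step $1/\log R$, so influence spreads at speed $O(\log^3R)$. Two equilibrium configurations coupled to agree in $B_R$ therefore agree in $B_{R/2}$ up to time $\sqrt R$, except with probability $O(R^{-\infty})$.

It follows that the contribution of a unit cube to $\hat J\circ\Psi^t$ has bounded moments. For $t+1\le\sqrt R$ it is, up to $O(R^{-\infty})$ in $L^2$, a function of the initial configuration within distance $R$, and this function does not depend on $L$. By (F3), covariances at distance $r\ge CT^2$ are $O(r^{-\infty})$, and the remaining ones converge at the rate $O(L^{-\infty})$. This proves the first and last claims, since $\hat J_\xi$ has mean zero by translation invariance.

In the same way, $L^{-d}\Cov(\hat J,Q)$ converges at the rate $O(L^{-\infty})$. Covariances with $Q$ are derivatives of means with respect to the parameters of the Gibbs state, and $\mathbf A_a$ is the Jacobian of the Euler fluxes. So the limit is zero by (F5).
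\end{proof}

\subsection{Scales}
Fix $K\in\N$. Let $m=m(K,d)$ be the integer chosen in Section \ref{sec:good}. Until the very end of the paper we set
\begin{equation}\label{scales}
T=\lceil\varphi^{-K}\rceil,\quad L=T^3,\quad W=\log L,\quad \kappa=\frac1{50(2m+1)},\quad\lambda=\varphi^\kappa,\quad \ell_a=\Big\lceil\frac{\lambda^a}\varphi\Big\rceil .
\end{equation}
Thus $\varphi^{-9/10}\le\ell_5\ll\dots\ll\ell_1$, and $\ell_1$ is a small fraction of the mean free path.

All estimates concern a bounded number of particles and curves, and hold for small $\varphi$. We write $a\lesssim b$ for $a\le W^Cb$, where $C$ may depend on these numbers, on $K$ and on $d$. A term is \emph{negligible} if it can be made smaller than any prescribed power of $\varphi$, and we omit such terms. Every function we integrate is bounded by a power of $L$ times a polynomial in the velocities. Initial speeds above $W$ are therefore negligible. By conservation of energy, a bounded set of particles then travels at most $CW\ell_1$ in time $\ell_1$. Two particles are \emph{close} if their distance is at most $W^3\ell_1$.

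\subsection{Linked sets}
Fix a time window $[-h,h]$ with $1\le h\le\ell_1$. The \emph{trajectory} of an admissible set is its evolution in the absence of all other particles. Two trajectories or curves \emph{meet} if they come within distance $1$ at some time of the window. The letter $\Gamma$ denotes a finite family of curves with speeds $\lesssim1$, defined on parts of the window.

\begin{definition}
A \emph{cluster} is a single particle, or an admissible disjoint union of two clusters whose trajectories meet. A set $S$ is \emph{linked} to $(\Gamma,Y)$ if it is a disjoint union of clusters $S_1,\dots,S_r$, where the trajectory of $S_i$ meets $\Gamma$ or the trajectory of an admissible subset of $Y\cup S_1\cup\dots\cup S_{i-1}$. We omit $\Gamma$ when it is empty.
\end{definition}

Ordering the collisions by $|t|$ shows that every connected component of a collision graph is a cluster. By induction on the size, if $A$ is a nonempty subset of a cluster $Z$, then $Z\setminus A$ is linked to $A$. Consequently,
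\begin{equation}\label{hered}
S\text{ linked to }(\Gamma,Y)\quad\Longrightarrow\quad S\setminus Y'\text{ linked to }(\Gamma,Y\cup Y').
\end{equation}
Hence unions of linked sets are linked, and every configuration $z$ has a largest linked subset $z^*$. The trajectory of any subset of $z\setminus z^*$ meets neither $\Gamma$ nor the trajectory of a subset of $Y\cup z^*$.

\begin{lemma}\label{tree}
The sets of $s$ particles linked to $(\Gamma,Y)$ have $\nu^s$-measure $\lesssim(\varphi h)^s$. Moreover, $\PP(|z^*|>n)\lesssim L^d\lambda^n$.
\end{lemma}
\begin{proof}
The translations of a cluster for which its trajectory meets a given curve fill a volume $\lesssim h$. Integrate over the translation of $S_r$, then over the relative translations used in forming $S_r$, from the last to the first, and continue with $S_{r-1},\dots,S_1$. Each of the $s$ translations gives a factor $\lesssim\varphi h$.

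If $|z^*|>n$, then $z$ contains a cluster or a linked set whose size lies in $(n,2n]$. The second claim now follows from (F2).
\end{proof}

\section{The hierarchy of kernels}\label{sec:ker}

For a function $g$ of the configuration and an admissible set $Y$, define
\[
D_Yg(z)=\sum_{B\subset Y}(-1)^{|Y\setminus B|}g(z\cup B),\qquad c[g](Y)=\E\big[D_Yg\,\big|\,z\cup Y\text{ admissible}\big].
\]
We set $c[g]=0$ on other sets, and write $c_s[g]$ for the restriction to $s$ particles. Norms of kernels are taken in $L^2(\nu^s)$. Note that $g(z\cup B)=\sum_{A\subset B}D_Ag(z)$.

Let $F_\Gamma$ be the event that the trajectory of $z$ does not meet $\Gamma$. It depends only on $z^*$, and $\PP(F_\Gamma)\ge1/2$ by Lemma \ref{tree}. If the positions of $Y$ lie on $\Gamma$ at time $0$, we set
\[
c_\Gamma[g](Y)=\E[D_Yg\,|\,F_\Gamma].
\]
The kernels $c$ satisfy good $L^2$ bounds, while the kernels $c_\Gamma$ transform exactly under the flow. We prove both facts and compare the two.

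\begin{lemma}\label{bessel}
For every $s$ we have $\|c_s[g]\|\le C_s\|g\|_{L^2(\PP)}$.
\end{lemma}
\begin{proof}
Consider the random measure $\mathfrak n(dy)=\sum_{y'\in z}\delta_{y'}(dy)-\ind_{\{z\cup y\text{ admissible}\}}\nu(dy)$. For $f$ supported on admissible $s$-tuples, (F2) gives
\[
\int f(Y)\,\PP(z\cup Y\text{ admissible})\,c[g](Y)\,d\nu^s=\E\Big[g\int f\,d\mathfrak n^{\otimes s}\Big].
\]
The probability on the left is at least $1/2$.

Inserting a particle changes $\mathfrak n$ only within distance $1$. So, by (F2), the measure $\E[\mathfrak n^{\otimes s}\otimes\mathfrak n^{\otimes s}]$ vanishes wherever one of the $2s$ points is at distance more than $1$ from all the others. On the remaining pairs of admissible tuples, every point of each tuple is within distance $1$ of the other tuple. There the measure is dominated by a finite sum of products of $\nu$, with some points of the two tuples identified. Both marginals of its absolute value are thus at most $C_s\nu^s$. By the Cauchy--Schwarz inequality $\E|\int f\,d\mathfrak n^{\otimes s}|^2\le C_s\|f\|^2$, and the lemma follows by duality.
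\end{proof}

\begin{lemma}\label{expand}
Let $Y\subset Y_0$ be admissible. Let $F(z)$ depend only on the part $z^*$ linked to $(\Gamma,Y_0)$, and vanish unless $z\cup Y$ is admissible. Assume $|F|\lesssim1$ when $|z^*|$ is bounded. Then, for $n$ large enough,
\[
\big|\E[F\,D_Yg]-\E[F]\,c[g](Y)\big|^2\lesssim\lambda\sum_{r=1}^n\int|c[g](Y\cup B)|^2\,d\nu^r(B),
\]
where $B$ ranges over sets lying within distance $W^2\ell_1$ of $\Gamma\cup Y_0$.
\end{lemma}
\begin{proof}
Let $I_S(z)$ be the indicator that no nonempty subset of $z$ is linked to $(\Gamma,Y_0\cup S)$. Summing over the value $S$ of $z^*$ and using (F2),
\[
\E[F\,D_Yg]=\sum_{s\ge0}\frac1{s!}\int_{S\text{ linked}}F(S)\sum_{B\subset S}\E[I_S\,D_{Y\cup B}\,g]\,d\nu^s(S).
\]
The same decomposition, applied to the indicator that $z\cup Y\cup B$ is admissible, gives
\[
\E[I_SD_{Y\cup B}\,g]=\PP(z\cup Y\cup B\text{ admissible})\,c[g](Y\cup B)-\sum_{s\ge1}\frac1{s!}\int\sum_{B'\subset S'}\E[I_{S\cup S'}D_{Y\cup B\cup B'}\,g]\,d\nu^s(S').
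\]
Here $S'$ is linked to $(\Gamma,Y_0\cup S)$ and $Y\cup B\cup S'$ is admissible.

At each use of these identities, discard the event that the linked part has more than $n_0$ particles, and iterate the second identity $n_0$ times. By Lemma \ref{tree}, the discarded terms and the remainder are negligible for large $n_0$. We obtain
\[
\E[F\,D_Yg]=w_0\,c[g](Y)+\sum_{r=1}^n\int w_r(B)\,c[g](Y\cup B)\,d\nu^r(B),
\]
with weights independent of $g$. The particles integrated out in $w_r(B)$ are linked to $(\Gamma,Y_0\cup B)$ by \eqref{hered}. Hence Lemma \ref{tree} gives $|w_r|\lesssim1$ and $\int|w_r|\,d\nu^r\lesssim\lambda$. The same computation with $1$ in place of $D_Yg$ shows that $w_0=\E F$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

For $A\subset B$, let $(\Psi^tB)_A$ be the state at time $t$ of the particles of $A$ in the evolution of $B$. Let $\Gamma^t$ be the family $\Gamma$ with the time origin moved to $t$.

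\begin{lemma}\label{transport}
Let $1\le|t|\le\ell_1$, and let $\Gamma$ contain the trajectories of all subsets of $Y$ between the times $0$ and $t$. Then
\begin{equation}\label{mix}
c_\Gamma[g\circ\Psi^t](Y)=\sum_{A\subset B\subset Y}(-1)^{|Y\setminus B|}\,c_{\Gamma^t}[g]\big((\Psi^tB)_A\big),
\end{equation}
and the sum may be restricted to those $A$ to which $Y\setminus A$ is linked, with $h=|t|$. On that event, the image of $\nu^{|Y|}$ under $Y\mapsto(\Psi^tB)_A$ is $\lesssim(\varphi|t|)^{|Y\setminus A|}\nu^{|A|}$.
\end{lemma}
\begin{proof}
On $F_\Gamma$ we have $\Psi^t(z\cup B)=\Psi^tz\cup\Psi^tB$, and $\Psi^t$ maps $F_\Gamma$ onto $F_{\Gamma^t}$. This gives \eqref{mix}. If a particle of $Y\setminus A$ lies outside the largest set linked to $A$, its presence in $B$ does not affect $(\Psi^tB)_A$. The sum over $B$ then vanishes.

For the last claim, let $B_0$ be the union of the collision components of $B$ that intersect $A$. Then $(\Psi^tB)_A=(\Psi^tB_0)_A$, and $Y\setminus B_0$ is linked to $B_0$. Integrate out $Y\setminus B_0$ by Lemma \ref{tree}, and change variables by the flow of $B_0$. At time $t$ the set $B_0\setminus A$ is linked to $A$, so it can be integrated out in the same way.
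\end{proof}

\begin{definition}
Let $\Pi$ be the orthogonal projection in $L^2(\gamma)$ onto the span of the entries of $\chi$, acting on the velocity of the first particle. The \emph{excess} of $f\in L^2(\nu^s)$ is
\[
\X(f)=\|(1-\Pi)f\|+\big\|\min(\ell_1|\nabla_{x_1}|,1)\,\Pi f\big\|.
\]
\end{definition}
Its elementary properties are collected in Lemma \ref{excess}.

\section{Statement of the main result}\label{sec:main}

In this section $L$ is a free parameter, which tends to infinity at fixed $\varphi$.

\begin{theorem}\label{main}
Let $d\ge2$ and $k\in\N$. There is $\varphi_k>0$ such that for all $0<\varphi\le\varphi_k$, $\xi\in2\pi\mathbb Z^d\setminus\{0\}$ and $t\in\R$,
\[
\limsup_{L\to\infty}\big\|\zeta_\xi\circ\Psi^{Lt}-e^{it\mathbf A(\xi)}\zeta_\xi\big\|_{L^2(\PP)}\le|t||\xi|\,\varphi^k .
\]
\end{theorem}

It follows from a Boltzmann--Gibbs principle to all orders: the Drude weights of the projected currents are smaller than every power of the density.

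\begin{theorem}\label{drude}
For every $k$, every entry of $\hat J$ and all small enough $\varphi$,
\[
\lim_{T\to\infty}\mathcal D(T)=\inf_T\mathcal D(T)\le\varphi^k .
\]
\end{theorem}

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main}, the density field $\zeta^0_\xi$ satisfies
\[
\limsup_{L\to\infty}\Big|\E\big[(\zeta^0_\xi\circ\Psi^{Lt})\,\overline{\zeta^0_\xi}\big]-\sigma-\frac\rho{\mathfrak c^2}\big(\cos(\mathfrak c|\xi|t)-1\big)\Big|\le|t||\xi|\,\varphi^k .
\]
\end{corollary}

\begin{remark}
The oscillating term has amplitude of order $\varphi$. Since $t$ may be any power of $1/\varphi$ and $k$ is arbitrary, Corollary \ref{cor} identifies every coefficient of \eqref{virial}.
\end{remark}

\section{Reduction to an almost invariant function}\label{sec:red}

We return to the scales \eqref{scales} and fix a scalar entry of $\hat J$. Let $G$ be $\hat J-\E\hat J$, clamped to the interval $[-L^{d+1},L^{d+1}]$. By Lemma \ref{local} and its proof, the clamping is negligible and $\|G\|\le CL^{d/2}$. Write $z=(X,V)$ and define
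\[
Ug=g\circ\Psi^1,\qquad \mathcal Sg(X,V)=\E_\Xi\, g\big(X,\sqrt{1-\delta^2}\,V+\delta\,\Xi\big),
\]
where $\Xi$ is a standard Gaussian vector. On $L^2(\PP)$, the operator $U$ is unitary and $0\le\mathcal S\le1$.

\subsection{Shadowing}
\begin{lemma}\label{shadow}
There is $C_1(d)$ such that, for $\delta=L^{-C_1}$ and all integers $0\le t\le T$,
\[
|\langle G,(U\mathcal S)^tG\rangle-\langle G,U^tG\rangle|\le1 .
\]
\end{lemma}
\begin{proof}
In this proof $C$ depends only on $d$. The number of particles is conserved and is at most $CL^d$.

\textit{Step 1: regular orbits.} Let $\epsilon$ be a negative integer power of $L$. Call $z$ regular if $|V|\le L^d$, all components over unit time intervals have diameter at most $L/8$, and during $[0,T+1]$:
\begin{itemize}
\item[(a)] two different pairs are never within distance $1+\epsilon$ at the same time;
\item[(b)] a pair within distance $1+\epsilon$ has $|(x_i-x_j)\cdot(v_i-v_j)|\ge\epsilon$;
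\item[(c)] at the multiples of $\epsilon^2$, no pair is within distance $1+\epsilon^3$.
\end{itemize}
The phase points at which (a) or (b) fails with $2\epsilon$ in place of $\epsilon$ have probability at most $L^C\epsilon^2$. An orbit violating (a) or (b) spends a time at least $\epsilon L^{-C}$ among these points. By stationarity, $z$ is therefore irregular with probability at most $L^C\epsilon$. We fix $\epsilon$ so small that this is at most $L^{-3d-3}$.

Along a regular orbit, each step $\Psi^{\epsilon^2}$ contains at most one collision, which is transversal. The step is smooth on a ball of radius $L^{-C}$, with two derivatives bounded by $L^C$.

\textit{Step 2: the boundary value problem.} Let $n=(T+1)\epsilon^{-2}$ and
\[
\mathcal F_0(z_0,\dots,z_n)=\big(X_0,\;X_n,\;(z_{a+1}-\Psi^{\epsilon^2}z_a)_{a<n}\big).
\]
We claim that $\|(D\mathcal F_0)^{-1}\|\le L^C$ at a regular orbit. A variation $(X',V')$ satisfies $\dot X'=V'$ in free flight. At a collision it is mapped to $(\mathcal RX',\mathcal R(V'+\mathcal KX'))$, where $\mathcal R$ is orthogonal and $\mathcal K$ is symmetric and nonnegative \cite{SC}. By (b), $\|\mathcal K\|\le L^C$.

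Remove the reflections $\mathcal R$ by an orthogonal change of frame at each collision. Then subtract from $X'$ a piecewise affine function with the prescribed end values and jumps. The remainder $\omega$ vanishes at both ends and solves
\[
-\ddot\omega+\sum_{\text{collisions}}\mathcal K_i\,\omega\,\delta_{t_i}=\mathfrak m,
\]
where $\mathfrak m$ is a measure whose mass $\|\mathfrak m\|$ is at most $L^C$ times the size of the data. Since $\mathcal K_i\ge0$,
\[
\sup|\omega|^2\le(T+1)\int|\dot\omega|^2\le(T+1)\|\mathfrak m\|\sup|\omega| .
\]
This bounds $\omega$, and the equation then bounds the total variation of $\dot\omega$. The claim follows.

\textit{Step 3: comparison.} Fix the Gaussian vectors used at the integer times. We may assume that their norms are at most $L^d$. Let $\mathcal F$ be the analogue of $\mathcal F_0$ with these kicks included, so that $\mathcal F-\mathcal F_0=O(\delta L^C)$ in $C^1$.

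By Step 2 and the inverse function theorem, both maps are injective on a ball of radius $L^{-C}$ around a regular orbit $\mathbf z$. Moreover, there is $\tilde{\mathbf z}$ within $\delta L^C$ of $\mathbf z$ with $\mathcal F(\tilde{\mathbf z})=\mathcal F_0(\mathbf z)$. It is a kicked orbit with the same end positions. The map $z_0\mapsto\tilde z_0$ is injective, because two regular orbits with the same image are $\delta L^C$-close and have the same value of $\mathcal F_0$.

Up to sign, $\det D\mathcal F_0$ is the Jacobian of $z_0\mapsto(X_0,X_n)$ along true orbits, and likewise for $\mathcal F$ and kicked orbits. So the Jacobian of $z_0\mapsto\tilde z_0$ is
\[
|\det D\mathcal F_0(\mathbf z)|\,/\,|\det D\mathcal F(\tilde{\mathbf z})|=1+O(\delta L^C).
\]
The Gibbs density changes by a factor of the same form. Thus the map preserves $\PP$ up to this factor, and its image has probability at least $1-2L^{-3d-3}$. Finally, the two orbits have the same collisions, so the values of $G$ along them differ by $O(\delta L^C)$. Since $|G|\le L^{d+1}$, the lemma follows for $C_1$ large.
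\end{proof}

\begin{proposition}\label{uprop}
There are $C_0(d)\in\N$ and a translation invariant function $u$ such that
\[
|u|+|\nabla_Vu|\le L^{C_0},\qquad\|u\|\le CL^{d/2},\qquad\|u\circ\Psi^1-u\|\le CL^{d/2}T^{-1/2},
\]
and
\begin{equation}\label{Dbound}
\mathcal D(T)\le L^{-d}\Cov(\hat J,u)+CT^{-1/2}.
\end{equation}
\end{proposition}
\begin{proof}
Let $a_t=2(T-t)/T^2$, $w=\sum_{t=1}^Ta_t(U\mathcal S)^{t-1}G$ and $u=\mathcal Sw$. The first two bounds are immediate. Summation by parts gives $\|U\mathcal Sw-w\|\le4\|G\|/T$. Since $0\le\mathcal S\le1$,
\[
\|w-u\|^2\le\|w\|^2-\|U\mathcal Sw\|^2\le8\|G\|^2/T,
\]
which yields the third bound. Finally,
\[
\Big\|\frac1T\sum_{t<T}U^tG\Big\|^2=\frac{\|G\|^2}T+\sum_{t=1}^Ta_t\langle G,U^tG\rangle .
\]
By Lemma \ref{shadow}, the last sum is $\langle G,Uu\rangle+O(1)$. Together with Lemma \ref{local}, this gives \eqref{Dbound}.
\end{proof}

\subsection{The contraction estimate}
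From now on $c=c[u]$ and $c_\Gamma=c_\Gamma[u]$. In an estimate concerning $s$ particles we write
\[
\X_*=\mathsf e+\max_{1\le r\le s'}\X(c_r),\qquad\mathsf e=\varphi^{-3}L^{d/2}T^{-1/2},
\]
where $s'$ depends only on $s,K,d$ and may increase from line to line. The heart of the paper is the following.

\begin{proposition}\label{contraction}
For every $s\ge1$ we have $\X(c_s)\lesssim\lambda^{1/4}\X_*$.
\end{proposition}

We record the bounds which will be used in its proof. By Lemma \ref{bessel} and Hardy's inequality, Lemma \ref{excess}(i),
\begin{equation}\label{close}
\|c_s\ind_{\{\text{some pair is close}\}}\|\lesssim\X_* .
\end{equation}
By Lemmas \ref{bessel} and \ref{expand}, there are functions $\mathcal M[g]$ and $\mathcal N$, independent of $\Gamma$, such that
\begin{align}
|c_\Gamma[g](Y)|&\lesssim\mathcal M[g](Y),&\|\mathcal M[g]\|&\lesssim\|g\|,\label{M}\\
|c_\Gamma(Y)-c(Y)|&\lesssim\lambda^{1/2}\mathcal N(Y),&\|\mathcal N\|&\lesssim\X_* .\label{N}
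\end{align}
In \eqref{N} we require every curve of $\Gamma$ to stay within $W^2\ell_1$ of $Y$. The sets $Y\cup B$ of Lemma \ref{expand} then contain a close pair, so that \eqref{close} applies. This requirement is met whenever we use \eqref{N}. Lastly, for integers $|t|\le\ell_1$,
\begin{equation}\label{et}
e_t:=u-u\circ\Psi^t\quad\text{satisfies}\quad\|e_t\|\le\varphi^2\X_* .
\end{equation}

\section{Geometric estimates}\label{sec:geo}

\begin{lemma}\label{aim}
Suppose that a curve with speed $\lesssim1$ is at distance at least $\ell_4/2$ from $x$ at time $t_0$. Then the velocities $|v|\lesssim1$ for which the line $x+(t-t_0)v$ meets the curve have Lebesgue measure $\lesssim\ell_4^{1-d}$.
\end{lemma}
\begin{proof}
A meeting with $|t-t_0|\in[n,n+1]$ requires $n\gtrsim\ell_4$, and confines $v$ to two balls of radius $\lesssim1/n$. Sum over $n$.
\end{proof}

\subsection{Chains of collisions}
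Let $\ell=\ell_5$ and $t_*=(2m+2)\ell$. A \emph{chain} consists of one particle, the \emph{carrier}, which collides successively with partners $j=-m,\dots,m$, at times $t_j$ and with normals $\omega_j$. At collision $j$ the velocity of the carrier changes from $v_{j-1}$ to $v_j$, and that of the partner from $w_j^-$ to $w_j^+$. The relative velocities are $r_j^-=v_{j-1}-w_j^-$ and $r_j^+=v_j-w_j^+$.

We extend all flights to straight lines, and denote by $y_j^\pm$ the two lines of partner $j$. The subchain $\Sigma[a,b]$ consists of the carrier and the partners $a,\dots,b$, with the first and last flights of the carrier extended. Unless another time is specified, lines and subchains are identified with their states at time $0$.

We draw the parameters independently as follows:
\begin{itemize}
\item $v_{-m-1}$ and all $w_j^-$ have law $\gamma$;
\item the axes $\pm\omega_j$ are uniform, with the signs that make the collisions incoming;
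\item $t_0$ is uniform in $[-\ell,\ell]$, and the gaps $t_{j+1}-t_j$ are uniform in $[\ell,2\ell]$;
\item the position $x$ of partner $0$ at time $t_0$ is distributed according to $\varphi\,dx$.
\end{itemize}
A collision exchanges the normal components of two independent Gaussian vectors, so this law is invariant under time reversal.

The carrier does not feel the tangential velocity of a partner. We therefore obtain a \emph{twin} chain by replacing the component of $w_0^\pm$ orthogonal to $\omega_0$ by an independent Gaussian one. Only the lines of partner $0$ change, and we call the new ones $\tilde y_0^\pm$. Let $\mu$ be the law of the pair $\varpi$ of twin chains. Its four \emph{corners} are $(y^1,y^2,y^3,y^4)=(y_0^-,y_0^+,\tilde y_0^+,\tilde y_0^-)$, and we write
\[
\square f=f(y^1)-f(y^2)+f(y^3)-f(y^4).
\]
Each corner has law $\nu$, and all four pass through $x$ at time $t_0$. The velocities of $y^1,y^3$ are independent Gaussians, and those of $y^2,y^4$ result from them by a collision with axis $\omega_0$.

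Suppose that a given velocity $v$ collides with a Gaussian one along a uniform axis. In polar coordinates around $v$, one sees that each of the three other velocities involved has density at most $C(1+|\cdot-v|^{1-d})$. Hence
\begin{equation}\label{anti}
\text{each of them lies in a given set of Lebesgue measure $a$ with probability at most $Ca^{1/d}$.}
\end{equation}

\begin{definition}
The pair $\varpi$ is \emph{good} if in both chains all speeds are at most $W^2$,
\[
|r_j^-\cdot\omega_j|\ge W^{-1},\qquad|r_j^+\cdot r_{j+1}^-|\ge W^{-2},
\]
and any two lines with no collision in common stay at distance at least $\ell^{3/4}$ for $|t|\le t_*$.
\end{definition}
All subchains of a good chain are hard sphere trajectories for $|t|\le t_*$.

\begin{lemma}\label{good}
Given $t_0$ and any one corner, of speed at most $CW$, the pair $\varpi$ is good with probability $1-o(1)$, uniformly as $\varphi\to0$.
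\end{lemma}
\begin{proof}
Generate the collisions outward from the middle one. Going forward, each $w_j^-$ is a fresh Gaussian, and by reversibility so is each $w_j^+$ going backward. With probability $1-o(1)$ all speeds are at most $CW$, and the two displayed conditions hold, since each excludes a slab of width $O(1/W)$. Likewise, at each collision the velocities of the carrier differ by at least $1/W$ from each other and from those of the partner.

We show inductively that lines with no common collision stay at distance $\gtrsim\ell$. A new collision point lies on the current line of the carrier, at least a time $\ell$ away from the previous collision. It is therefore at distance $\gtrsim\ell$ from all other lines drawn so far. A new line stays at distance $\gtrsim\ell$ from these unless its velocity lies in one of finitely many cones of aperture $W^{-C}$. For $C$ large this has probability $o(1)$ by \eqref{anti}.
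\end{proof}

Fix $-1\le k<m$. Let $\Sigma=\Sigma[-m,k]$, $\Sigma^+=\Sigma[-m,k+1]$ and $y=y_{k+1}^-$, so that $\Sigma^+=\Sigma\cup y$ at time $-t_*$. The subchain $\Sigma$ has $n=k+m+1\ge m$ collisions. Let $\Sigma^\theta$ be obtained from $\Sigma$ by adding $\theta$ to the velocity of the carrier at time $-t_*$, where $\theta$ is uniform in the ball of radius $\ell^{-n-1/2}$.

\begin{lemma}\label{kick}
If $\varpi$ is good, then $\Sigma^\theta$ has the same sequence of collisions as $\Sigma$, and it meets $y$ with probability $\lesssim\ell^{-1/2}$. On the good event, the laws of $\Sigma$, $\Sigma^+$ and $\Sigma^\theta$ have densities $\lesssim\varphi^{-1/10}$ with respect to products of $\nu$. The joint law of $(\Sigma^\theta,y)$ has density $\lesssim\varphi^{1/3}$.
\end{lemma}
\begin{proof}
Consider a collision with normal $\omega$ and relative velocities $r^\pm$, in which only the carrier is varied, by $(x',v')$. Let $\beta$ be the component of $x'$ orthogonal to $r^-$. The normal varies by
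\[
\omega'=\beta-\frac{\beta\cdot\omega}{r^-\cdot\omega}\,r^-,
\]
and the outgoing velocity of the carrier varies by
\[
\mathcal B\beta+O(|v'|),\qquad\mathcal B\beta=-(r^-\cdot\omega')\omega-(r^-\cdot\omega)\omega' .
\]
The variation of its position does not increase. The map $\mathcal B$ sends $(r^-)^\perp$ to $(r^+)^\perp$, and $|\mathcal B\beta|\ge|r^-\cdot\omega||\beta|$. On a good chain, $\mathcal B$, the projection from $(r_j^+)^\perp$ to $(r_{j+1}^-)^\perp$, and their inverses, all have norms $\lesssim1$.

Differentiate with respect to $\theta$ in a unit direction, and number the collisions from $1$. By induction, the variations at the $i$-th collision are $\lesssim\ell^i$, and
\[
|\beta_{i+1}-\ell\,\mathcal B_i'\beta_i|\lesssim\ell^i,\qquad\text{with }\ \|\mathcal B'_i\|+\|(\mathcal B'_i)^{-1}\|\lesssim1 .
\]
For $|\theta|\le2\ell^{-n-1/2}$, the normals and velocities of $\Sigma$ thus change by $\lesssim\ell^{-1/2}$, and the positions by $\lesssim\ell^{1/2}$. By a continuity argument, all collisions persist and no new one appears. Only the last flight of the carrier can meet $y$.

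Now let $\theta$ move on a line orthogonal to the first relative velocity, so that $|\beta_1|\ge\ell/2$. The matrices $\mathcal B_i'$ vary by $\lesssim\ell^{-1/2}$. Hence the derivative of the impact parameter of the last flight relative to $y$ equals a fixed vector of length $\gtrsim\ell^{n+1}$, up to a relative error $\lesssim\ell^{-1/2}$. The carrier can meet $y$ only on a segment of length $\lesssim\ell^{-n-1}$. By Fubini's theorem, such $\theta$ fill a fraction $\lesssim\ell^{-1/2}$ of the ball of radius $2\ell^{-n-1/2}$.

For the densities, work at time $-t_*$. The position of partner $j$ satisfies $dx_j=|r_j^-\cdot\omega_j|\,dt_j\,d\omega_j$. So $\Sigma$ and $\Sigma^+$ have densities $\lesssim(\varphi\ell)^{-(2m+1)}\le\varphi^{-1/10}$, and the same follows for $\Sigma^\theta$. The density of $(\Sigma^\theta,y)$ at a given point is an average over $\theta$ of the density of $\Sigma^+$. If one $\theta$ contributes, then all others that do are perturbations of that good chain which still meet $y$. This gives the extra factor $\ell^{-1/2}\le\varphi^{9/20}$. The bounds carry over to time $0$ by (F1), with $\Sigma^\theta$ and $y$ evolved separately.
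\end{proof}

\subsection{Heating a slow cluster}
A group of nearly touching spheres with almost equal velocities does not disperse by itself. We break it with one additional particle.

\begin{lemma}\label{heat}
Let $Z$ consist of at least two particles, with relative speeds at most $\lambda^{1/2}$. There is a probability law for an additional particle $q$, with density $\lesssim(\varphi\ell_3)^{-1}$ with respect to $\nu$, under which the evolution of $Z\cup q$ has the following properties.
\begin{enumerate}
\item[(i)] The particle $q$ collides with $Z$ during $[0,3\ell_3]$. At both ends of this interval it has distance at least $2\ell_4$, and relative speed at least $1/2$, from every particle of $Z$.
\item[(ii)] At time $3\ell_3$, two particles of $Z$ have relative speed at least $\lambda^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar x$ and $\bar v$ be the center of mass of $Z$ and its velocity, and set $\alpha=W^{-10}$, $\beta=W^{-2}$. Draw $t_1$ uniformly in $[\ell_3,2\ell_3]$. Draw $v_q$ from $\gamma$, conditioned on $|v_q|\le W$ and $|v_q-\bar v|\ge2$. Draw $\omega$ uniformly among the unit vectors with $\alpha\le-\omega\cdot(v_q-\bar v)\le2\alpha$.

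The law of $\omega$ has density at most $CW$. So, with probability at least $1/2$, the positions of $\Psi^{t_1}Z$ satisfy
\[
|\omega\cdot(x_i-x_l)|\ge\beta|x_i-x_l|,\qquad|\omega\wedge(x_i-\bar x)|\ge\beta|x_i-\bar x|\qquad\text{for all }i,l.
\]
We condition on this. Let particle $1$ maximize $\omega\cdot x_i$, and let $q$ be at $x_1+\omega$ at time $t_1$.

Pass to the frame moving with velocity $\bar v$, with the origin at $(t_1,x_1)$. Then $|x_i|\ge1$ and $\omega\cdot x_i\le-\beta|x_i|$ for $i\ne1$. Let $e$ be the component of $v_q$ orthogonal to $\omega$, so that $|e|\ge1$. Before the impact,
\[
E:=\sum_{i\in Z}|v_i|^2+|v_q-e|^2\le5\alpha^2 .
\]
As long as this bound holds, the position of $q$ relative to particle $i$ at time $t$ is
\begin{equation}\label{relpos}
\omega+te-x_i+O(\alpha|t|).
\end{equation}
For $i\ne1$ this vector has length greater than $1$. Indeed, its component along $\omega$ exceeds $1$ if $|t|\le4|x_i|$, and its component along $e$ does otherwise. For $i=1$ and $t<0$, the component along $\omega$ exceeds $1$ because $\lambda^{1/2}\ll\alpha$. So the impact is the first contact, and the formula $dx_q=|\omega\cdot(v_q-v_1)|\,dt_1\,d\omega$ gives the density bound.

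For $i=1$ and $t\ge0$, a contact requires $t|e|^2\le C\alpha$. Its normal $\omega'$ then satisfies $\omega'=\omega+O(\alpha)$ and $e\cdot\omega'\ge0$. An impulse $\iota\omega'$ on $q$, with $\iota>0$, changes $E$ by $-2\iota\,e\cdot\omega'\le0$. Hence the bound on $E$ persists. For $|t|\ge\ell_3$, the vector \eqref{relpos} has length at least $\beta\ell_3/4$. This proves (i).

Let $D\ge1$ be the diameter of $Z$ at the impact. We have $|\bar x|\ge-\omega\cdot\bar x\ge\beta D/C$, so $|\bar x\wedge\omega|\ge\beta^2D/C$. Each impulse changes the angular momentum of $Z$ about its center of mass by $\iota(\bar x\wedge\omega+O(\alpha D))$, and the first has $\iota\ge\alpha/2$. The initial angular momentum is $O(\lambda^{1/2}D)$. After the last impulse, the internal kinetic energy of $Z$ is therefore at least $\alpha^2\beta^4/C\gg\lambda$. It is conserved from then on, which proves (ii).
\end{proof}

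\section{Good chains and collision invariance}\label{sec:good}

We now fix $m=4K(C_0+d)$, so that $L^{C_0+d}\ell^{-m}\le1$.

\begin{proposition}\label{rect}
Let $s\ge0$. There is a function $\mathcal E(Y,\varpi)$ with
\[
\int\mathcal E^2\,d\nu^s(Y)\,d\mu(\varpi)\lesssim\varphi^{1/3}\X_*^2
\]
and the following property. If $Y$ is admissible, $\varpi$ is good and $\dist(x,Y)\ge\ell_4$, then there is a family $\Gamma_0$ of boundedly many curves, within distance $\ell_4$ of $Y\cup\{x\}$, such that
\[
|\square\,c_\Gamma(Y\cup\cdot)|\lesssim\mathcal E(Y,\varpi)
\]
for every $\Gamma\supset\Gamma_0$ whose curves stay within distance $\ell_1$ of $Y\cup\{x\}$.
\end{proposition}
\begin{proof}
For $|t|\le t_*$ the chains stay far from the trajectories of all subsets of $Y$. Let $\Gamma_0$ consist of these trajectories, and of those of all lines, subchains and perturbed subchains used below. For any such configuration $\Sigma$, set
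\[
H(\Sigma)=\E\big[D_Yu(z\cup\Sigma)-D_Yu(z)\,\big|\,F_\Gamma\big]=\sum_{\emptyset\ne A\subset\Sigma}c_\Gamma(Y\cup A).
\]
Take $\Sigma,\Sigma^+,y,\theta$ as in Lemma \ref{kick}, with $\Sigma^\theta$ not meeting $y$. We claim that
\begin{equation}\label{peel}
H(\Sigma^+)\approx H(\Sigma^\theta\cup y)\approx H(\Sigma^\theta)+H(y)\approx H(\Sigma)+H(y).
\end{equation}
Here $\approx$ means that the difference has a majorant, independent of $\Gamma$, whose square has integral $\lesssim\varphi^{1/3}\X_*^2$ over $(Y,\varpi,\theta)$.

\textit{The middle relation.} The difference is $\sum_{\emptyset\ne A\subset\Sigma^\theta}c_\Gamma(Y\cup A\cup y)$. Since $\Sigma^\theta$ is a cluster, $\Sigma^\theta\setminus A$ is linked to $A$. By Lemmas \ref{tree} and \ref{kick}, the law of $A\cup y$ has density $\lesssim\varphi^{1/3}$. This set contains a close pair, so \eqref{close} and \eqref{N} give the claim.

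\textit{The outer relations.} Each compares two configurations whose states $\Sigma_1,\Sigma_2$ at time $-t_*$ differ by $\theta$ in one velocity. Write $u=e_{-t_*}+u\circ\Psi^{-t_*}$. The first term contributes kernels $c_\Gamma[e_{-t_*}](Y\cup A)$, where the law of $A$ has density $\lesssim\varphi^{-1/10}$, as above. They are controlled by \eqref{M} and \eqref{et}.

On $F_\Gamma$ the chain evolves independently of $z\cup B$, for every $B\subset Y$. So the second term contributes exactly $c_\Gamma[g](Y)$, where
\[
g(z)=u(\Psi^{-t_*}z\cup\Sigma_1)-u(\Psi^{-t_*}z\cup\Sigma_2),
\]
and $g=0$ if these configurations are not admissible. By Proposition \ref{uprop}, $|g|\le L^{C_0}\ell^{-m}\le L^{-d}$. Apply \eqref{M} for each fixed $(\varpi,\theta)$. Since $\mu$ has mass $\varphi L^d$, the integral of $\mathcal M[g]^2$ is $\lesssim1\le\varphi\X_*^2$. This proves \eqref{peel}.

Now use \eqref{peel} for $k=m-1,\dots,-1$, and also its time reversal. This gives
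\[
H(\Sigma[-m,-1])+\sum_{j\ge0}H(y_j^-)\;\approx\;H(\Sigma[-m,m])\;\approx\;H(\Sigma[1,m])+\sum_{j\le0}H(y_j^+).
\]
Thus $H(y_0^-)-H(y_0^+)$ is approximately equal to a quantity which is the same for the twin chain. Subtracting the two relations gives $\square H\approx0$, and $H(y)=c_\Gamma(Y\cup y)$.

For each good $\varpi$, with probability at least $1/2$ all the perturbations make the carrier miss, as required. We choose such perturbations for which the total majorant is at most twice its root mean square over the perturbations, and let $\mathcal E$ be this root mean square.
\end{proof}

\begin{corollary}\label{bgk}
For some $|t_0|\le\ell$, the function $f(x,v,Y)=c_s(\Phi^{-t_0}(x,v),Y)$ satisfies
\[
\|\ind_{\{\dist(x,Y)\ge\ell_4\}}(1-\Pi)f\|\lesssim\lambda^{1/2}\X_* .
\]
\end{corollary}
\begin{proof}
Fix $(x,Y,t_0)$. By Lemma \ref{gap}, $\|(1-\Pi)f\|^2_{L^2(\gamma)}$ is at most a constant times the conditional mean of $|\square c(Y\cup\cdot)|^2$. Since $\square$ annihilates $\Pi f$, Lemma \ref{good} shows that the bad pairs $\varpi$ contribute $o(1)\|(1-\Pi)f\|_{L^2(\gamma)}^2$. This is absorbed on the left.

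For good pairs, use Proposition \ref{rect} with $\Gamma=\Gamma_0$, and \eqref{N} at the four corners. Integrate over $(x,Y,t_0)$ and choose $t_0$.
\end{proof}

\section{Elimination of dense clusters}\label{sec:elim}

It remains to treat particles that are near another one. We first show that the kernels are almost invariant under the flow of $s$ spheres.

\begin{lemma}\label{flow}
For integers $|t|\le\ell_1$ we have $\|c_s\circ\Psi^t-c_s\|\lesssim\lambda^{1/2}\X_*$.
\end{lemma}
\begin{proof}
Apply \eqref{mix} to $u\circ\Psi^t=u-e_t$. By \eqref{M}--\eqref{et}, we may drop $e_t$ and replace $c_\Gamma$ and $c_{\Gamma^t}$ by $c$. The term $A=Y$ is $c(\Psi^tY)$. By Lemma \ref{transport}, the argument of each other term has a law $\lesssim\lambda\nu^{|A|}$.

Other terms occur only if $Y$ contains a cluster of at least two particles. In that case, let $Z$ be a nontrivial class of the equivalence relation generated by belonging to a common cluster. Subsets of $Z$ do not meet subsets of $Y\setminus Z$, so $A$ intersects $Z$. The terms with $|A\cap Z|\ge2$ contain a close pair, and \eqref{close} applies.

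For the terms with $|A\cap Z|=1$, fix $A\setminus Z$ and $B\setminus Z$. Since $|Z|\ge2$, the conservation laws give
\begin{equation}\label{cancel}
\sum_{B'\subset Z}(-1)^{|Z\setminus B'|}\sum_{(x,v)\in\Psi^tB'}\chi(v)=0 .
\end{equation}
We may therefore subtract from $c$ the function $c^\sharp$ of Lemma \ref{excess}(ii), taken in the variable of the particle in $A\cap Z$, with its position frozen at a point of $Z$. Each term is then bounded by $c^*$, and $\|c^*\|\lesssim\X_*$.
\end{proof}

Let $\mathcal H$ be the set of configurations in which some pair has distance at most $W\ell_2$ and relative speed at least $\lambda^{1/2}$. Let $\mathcal C$ be the set of configurations outside $\mathcal H$ in which some pair has distance at most $\ell_2$.

\subsection{Fast pairs}
\begin{lemma}\label{hot}
We have $\|c_s\ind_{\mathcal H}\|\lesssim\lambda^{1/4}\X_*$.
\end{lemma}
\begin{proof}
Averaging Lemma \ref{flow} over $t=1,\dots,\ell_1$, we get
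\[
\|c_s\ind_{\mathcal H}\|^2\lesssim\lambda\X_*^2+\int|c_s(Y)|^2\,\frac{\#\{t:\Psi^{-t}Y\in\mathcal H\}}{\ell_1}\,d\nu^s(Y).
\]
The particles travel much less than $L$, so the orbit has boundedly many collisions by (F4). Between collisions, a pair satisfies the conditions defining $\mathcal H$ for a time at most $2W\ell_2\lambda^{-1/2}$. The fraction is thus $\lesssim\lambda^{1/2}$. It vanishes unless $Y$ contains a close pair, so we conclude by \eqref{close}.
\end{proof}

\subsection{Slow pairs}
\begin{lemma}\label{cold}
We have $\|c_s\ind_{\mathcal C}\|\lesssim\lambda^{1/4}\X_*$.
\end{lemma}
\begin{proof}
Let $t=3\ell_3$ and $Y\in\mathcal C$. Join two particles if their distance is at most $\ell_2$, and let $Z$ be a nontrivial connected component. Its relative speeds are below $\lambda^{1/2}$, and we draw $q$ as in Lemma \ref{heat}. Until time $t$, subsets of $Z\cup q$ stay far from subsets of $Y\setminus Z$, and the diameter of $Z\cup q$ stays below $W\ell_2$.

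Apply \eqref{mix} to $Y\cup q$:
\begin{equation}\label{coldid}
c_\Gamma(Y\cup q)-c_\Gamma[e_t](Y\cup q)=\sum_{A\subset B\subset Y\cup q}\pm\,c_{\Gamma^t}\big((\Psi^tB)_A\big).
\end{equation}
Since $q$ is linked to $Y$, the restricted sum contains the term $-c_{\Gamma^t}(\Psi^tY)$. We estimate all the other terms in mean square.

The law of $Y\cup q$ has density $\lesssim\lambda^{-3}$, so the term with $e_t$ is controlled by \eqref{M} and \eqref{et}. If $A$ omits $i$ particles, the law of $(\Psi^tB)_A$ has density $\lesssim\lambda^{3(i-1)}$. For $i\ge1$ we can thus replace $c_{\Gamma^t}$ by $c$, using \eqref{N}.

\textit{Case 1: $i\ge2$.} We argue as in Lemma \ref{flow}, with $Z\cup q$ in place of $Z$. As $|Z\cup q|\ge3$, all terms needed for \eqref{cancel} belong to this case. The contribution is $\lesssim\lambda^{3/2}\X_*$.

\textit{Case 2: $i=1$.} Except for $A=B=Y$, the argument lies in $\mathcal H$. If $q$ is omitted, this is Lemma \ref{heat}(ii). If $q\in A$ and $B=Y\cup q$, it is Lemma \ref{heat}(i). If $q\in A=B$, it follows from the conservation of the internal energy of $A\cap(Z\cup q)$. By Lemma \ref{hot}, the contribution is $\lesssim\lambda^{1/4}\X_*$.

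\textit{Case 3: $i=0$, and the term $c_\Gamma(Y\cup q)$.} In both terms the argument belongs to the set $\mathcal T$ of pairs $(Y',q')$ with the following properties: the distance from $q'$ to $Y'$ is between $2\ell_4$ and $\ell_1$, and the line of $q'$ meets the trajectory of $Y'$ at a time in $[-t,t]$.

Draw $\varpi$ conditioned on $y^1=q'$. It is good with probability at least $1/2$. In that case, Proposition \ref{rect} and \eqref{N} bound the term by
\[
\mathcal E(Y',\varpi)+\sum_{j=2}^4\big(|c|+\mathcal N\big)(Y'\cup y^j).
\]
Choose a good $\varpi$ for which this is at most twice its conditional root mean square. We include in $\Gamma$ the two resulting families $\Gamma_0$, around the times $0$ and $t$. This does not affect the other estimates.

Given $(Y',y^j,t_0)$, the probability that $(Y',y^1)\in\mathcal T$ is $\lesssim\ell_4^{(1-d)/d}\le\varphi^{1/3}$, by Lemma \ref{aim} and \eqref{anti}. It vanishes unless $y^j$ is close to $Y'$. Hence the mean square of each of the two terms is $\lesssim\lambda^{-3}\varphi^{1/3}\X_*^2\le\lambda\X_*^2$.

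Altogether, \eqref{coldid} gives $\|\ind_{\mathcal C}\,c_s\circ\Psi^t\|\lesssim\lambda^{1/4}\X_*$. Lemma \ref{flow} completes the proof.
\end{proof}

\section{Convergence proof}\label{sec:conv}

\subsection{Proof of Proposition \ref{contraction}}
Let $f$ be as in Corollary \ref{bgk}. If $\dist(x,Y)<\ell_4$, the argument of $c_s$ lies in $\mathcal H\cup\mathcal C$. So Corollary \ref{bgk} and Lemmas \ref{hot} and \ref{cold} give
\begin{equation}\label{allbgk}
\|f\ind_{\{\dist(x,Y)<\ell_4\}}\|+\|(1-\Pi)f\|\lesssim\lambda^{1/4}\X_* .
\end{equation}
Let $\Theta=\Phi^{\ell_1}\times\Psi^{\ell_1}$ move the first particle freely and the others by their own flow. Let $\mathcal B$ be the set where the line of $\Phi^{-t_0}(x,v)$ meets the trajectory of $Y$ during $[0,\ell_1]$. Outside $\mathcal B$, the difference $f\circ\Theta-f$ is estimated by Lemma \ref{flow}.

If $\dist(x,Y)\ge\ell_4$, the section of $\mathcal B$ in $v$ has Lebesgue measure $\lesssim\ell_4^{1-d}$ by Lemma \ref{aim}. It is empty unless $x$ is close to $Y$. For a collision invariant $g$, the measure $g^2\gamma$ has density at most $C\|g\|^2_{L^2(\gamma)}$. Hence, by \eqref{allbgk} and \eqref{close},
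\[
\|f\ind_{\mathcal B}\|\lesssim\lambda^{1/4}\X_*+\ell_4^{(1-d)/2}\X_*\lesssim\lambda^{1/4}\X_* .
\]
The same argument, backward in time, bounds $\|f\ind_{\Theta\mathcal B}\|$. Therefore $\|f\circ\Theta-f\|\lesssim\lambda^{1/4}\X_*$. Parts (iii) and (iv) of Lemma \ref{excess} now give $\X(c_s)\le C\X(f)\lesssim\lambda^{1/4}\X_*$. \qed

\subsection{Proof of Theorem \ref{drude}}
Let $\X_s=\max_{r\le s}\X(c_r)$. By Proposition \ref{contraction}, for each $s$ there is $s'$ such that
\[
\X_s\le\lambda^{1/5}(\X_{s'}+\mathsf e)
\]
for small $\varphi$. The exponent $\kappa$ in $\lambda=\varphi^\kappa$ does not depend on $s$. We iterate $5K/\kappa$ times, and finish with the bound $\X_s\le C_sL^{d/2}$ of Lemma \ref{bessel}. This shows that $\X_s\le\mathsf e$ for every fixed $s$ and all small $\varphi$.

Since $u$ is translation invariant, $\Pi c_1=a\cdot\chi$ with a constant vector $a$. Let $w$ be $u-a\cdot Q$ minus its mean. Then
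\[
c_0[w]=0,\qquad c_1[w]=(1-\Pi)c_1,\qquad c_s[w]=c_s\quad(s\ge2).
\]
By \eqref{close}, all these kernels have norm $\lesssim\mathsf e$ on the configurations of diameter at most $W^3\ell_1$.

Let $F_y(z)=\hat\jmath(y,z\cup y)$ if $z\cup y$ is admissible, and $F_y(z)=0$ otherwise. It depends only on the part of $z$ linked to $y$. By Lemma \ref{local} and (F2), up to a negligible term,
\[
\Cov(\hat J,u)=\E[\hat Jw]=\int\E\big[F_y\,(w+D_yw)\big]\,d\nu(y).
\]
Apply Lemma \ref{expand} with $Y_0=\{y\}$, once with $Y=\emptyset$ and once with $Y=\{y\}$. Only kernels of $w$ on sets within distance $W^2\ell_1$ of $y$ appear. The Cauchy--Schwarz inequality in $y$ gives
\[
|\Cov(\hat J,u)|\lesssim L^{d/2}\ell_1^{d/2}\,\mathsf e\le\varphi^{-3-d/2}L^dT^{-1/2}.
\]
By \eqref{Dbound}, $\mathcal D(T)\le\varphi^{K/2-4-d/2}$ for small $\varphi$, and $K$ is arbitrary. Finally, $T\sqrt{\mathcal D(T)}$ is subadditive in $T$, so $\mathcal D(T)$ converges to its infimum. \qed

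\subsection{Proof of Theorem \ref{main}}
Fix a small $\varphi$. By Theorem \ref{drude}, we can fix $T$ with $\mathcal D(T)\le\varphi^{2k+2}$ for all entries of $\hat J$. Now let $L\to\infty$.

Expand $e^{i\xi\cdot x/L}$ to first order on each collision component. The remainder is $L^{-2}$ times a modulated sum of local functions, which has mean zero and is estimated as in Lemma \ref{local}. Thus, in $L^2(\PP)$,
\[
\zeta_\xi\circ\Psi^1=e^{i\mathbf A(\xi)/L}\zeta_\xi+\frac iL\,\xi\cdot\hat J_\xi+O(L^{-2}).
\]
For $t>0$ and $n=\lfloor Lt\rfloor$, iteration gives
\[
\zeta_\xi\circ\Psi^{Lt}-e^{it\mathbf A(\xi)}\zeta_\xi=\frac iL\sum_{r<n}e^{i(n-1-r)\mathbf A(\xi)/L}\,\xi\cdot\hat J_\xi\circ\Psi^r+O(L^{-1}).
\]
The matrix $\mathbf A(\xi)\,\mathrm{diag}(\sigma,\rho,\dots,\rho)$ is symmetric and $\sigma/\rho$ is close to $1$, so the exponentials are uniformly bounded. They vary by $O(T/L)$ on blocks of $T$ consecutive terms. Applying Lemma \ref{local} on each block, we see that the upper limit of the norm is at most $Ct|\xi|\varphi^{k+1}$. Negative times follow by stationarity. \qed

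\medskip
\noindent\textbf{Proof of Corollary \ref{cor}.} The covariance of $\zeta_\xi$ converges to $\mathrm{diag}(\sigma,\rho,\dots,\rho)$. Since $\mathbf A(\xi)^3=\mathfrak c^2|\xi|^2\mathbf A(\xi)$, the first diagonal entry of $e^{it\mathbf A(\xi)}$ is $1+\frac{\rho}{\sigma\mathfrak c^2}(\cos(\mathfrak c|\xi|t)-1)$. The claim follows from Theorem \ref{main}. \qed

\appendix
\section{Auxiliary results}

\begin{lemma}\label{excess}
Let $f(x,v,Y)\in L^2(\nu^s)$ vanish for non-admissible $Y$, and let $R\lesssim\ell_1$.
\begin{enumerate}
\item[(i)] We have $\|f\ind_{\{\dist(x,Y)\le R\}}\|\lesssim\X(f)+(\ell_1/L)^{d/2}\|f\|$.
\item[(ii)] There are $f^\sharp=\Pi f^\sharp$ and $f^*$, with $\|f^*\|\lesssim\X(f)$, such that $|f(x,v,Y)-f^\sharp(x',v,Y)|\le f^*(x,v,Y)$ whenever $|x-x'|\le R$.
\item[(iii)] For $|t|\le\ell_1$ we have $\|f(x+tv,v,Y)-f\|\le C\X(f)$.
\item[(iv)] With $\Theta=\Phi^{\ell_1}\times\Psi^{\ell_1}$, we have $\X(f)\le C\big(\|(1-\Pi)f\|+\|f\circ\Theta-f\|\big)$.
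\end{enumerate}
\end{lemma}
\begin{proof}
Let $f^\sharp$ be the part of $\Pi f$ with frequencies $|k|\le1/\ell_1$ in $x$. Then $\|f-f^\sharp\|+\ell_1\|\nabla_xf^\sharp\|\le C\X(f)$, which gives (iii). The supremum of the band-limited function $|\nabla_xf^\sharp|$ over balls of radius $R$ has norm $\lesssim\|\nabla_xf^\sharp\|$, by the Sobolev inequality. This gives (ii).

For (i), the zero frequency contributes the last term. The remaining part $g$ of $f^\sharp$ satisfies
\[
\sup_x|g|^2\le\Big(L^{-d}\sum_{0<|k|\le1/\ell_1}|k|^{-2}\Big)\int|\nabla_xg|^2dx\le CW\ell_1^{2-d}\int|\nabla_xg|^2dx,
\]
because $d\ge2$. It remains to integrate over a set of volume $CR^d$.

For (iv) we may assume $f=\Pi f$. Take the Fourier transform in $x$, and apply the spectral theorem to the unitary operator induced by $\Psi^{\ell_1}$ in $Y$. It then suffices to prove that
\[
\|(e^{i(k\cdot v+\tau)}-1)g\|_{L^2(\gamma)}\ge C^{-1}\min(|k|,1)\|g\|_{L^2(\gamma)}
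\]
for all $k\in\R^d$, $\tau\in\R$ and collision invariants $g$. The set where $|e^{i(k\cdot v+\tau)}-1|\le\epsilon\min(|k|,1)$ has Gaussian measure $O(\epsilon)$, and $\|g\|_{L^4(\gamma)}\le C\|g\|_{L^2(\gamma)}$. For a small fixed $\epsilon$, this set therefore carries at most half of $\|g\|^2_{L^2(\gamma)}$.
\end{proof}

The last lemma is the classical spectral gap for Maxwell molecules with cut-off.

\begin{lemma}\label{gap}
Let $v,w$ be independent with law $\gamma$, and let $v',w'$ result from their collision along a uniform axis. Then
\[
\|(1-\Pi)g\|^2_{L^2(\gamma)}\le C\,\E|g(v)+g(w)-g(v')-g(w')|^2 .
\]
\end{lemma}
\begin{proof}
The expectation equals $4\langle g,(1+\mathcal P-\mathcal K_1-\mathcal K_2)g\rangle$. Here $\mathcal P$ is the mean, and $\mathcal K_1,\mathcal K_2$ are the averages over the axis of the conditional expectations given the normal and the tangential component. They preserve the Hermite degree. A product of $d$ independent copies of either projection of $\R^d$ has norm less than $1$ almost surely. Hence the norm of $\mathcal K_i$ in degree $n$ tends to zero, and $\mathcal K_i$ is compact. The null space of the form consists of the collision invariants \cite{CIP}, and the lemma follows.
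\end{proof}

\end{document}
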